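\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\E{{\mathbb E}}\def\PP{{\mathbb P}}\def\Z{{\mathbb Z}}\def\C{{\mathbb C}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}\def\cT{{\mathcal T}}\def\e{\varepsilon}\def\1{{\bf 1}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\Tr{\operatorname{Tr}}
\def\la{\langle}\def\ra{\rangle}\def\ls{\lesssim}\def\HS{{\rm HS}}

\begin{document}

\title[Sharp localization lengths in dimension 2]{Sharp localization lengths for the
$n$-orbital Anderson model with Cauchy disorder in dimension 2}
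\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, to leading exponential order, the localization length of the
two-dimensional Anderson model with $n$ orbitals per site and real symmetric Cauchy
disorder. In any bounded energy interval the spectrum is pure point for large $n$, and
all but a vanishing fraction of the eigenfunctions have localization length
$\exp((\pi+o(1))\sigma)$. Here $\sigma\asymp n$ is the Drude conductivity in units of
$e^2/h$. This is the value predicted by the scaling theory of localization, including
the constant $\pi$. The proof follows the renormalization flow of the conductivity from
$\sigma$ down to a small power of $n$, and continues from there by a non-perturbative
argument.
\end{abstract}

\maketitle

\section{Introduction}

The $n$-orbital Anderson model in dimension two is the random operator
$$
(H\psi)(v)=-\sum_{|v'-v|=1}\psi(v')+V_v\psi(v)
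$$
on $\ell^2(\Z^2;\C^n)$, where the $V_v$ are i.i.d.\ real symmetric matrices. Orbital
models go back to Wegner \cite{We}. Their Drude conductivity $\sigma$ is proportional to
$n$, so that large $n$ plays the role of small disorder. We take $V_v$ from the Cauchy
ensemble, the matrix version of Lloyd's model \cite{Ll}, and prove that most
eigenfunctions have localization length
\begin{equation}\label{main}
\exp\big((\pi+o(1))\sigma\big),\qquad n\to\infty .
\end{equation}

Formula \eqref{main} is a central prediction of the scaling theory of Abrahams, Anderson,
Licciardello and Ramakrishnan \cite{AALR}; see also \cite{GLK,LR}. In that theory,
interference lowers the conductivity at length $L$ to $\sigma-\frac1\pi\log L$, and
localization sets in when this is of order one.

The known lower bounds on localization lengths are much smaller than \eqref{main}. For
the scalar model with coupling $\lambda$, where $\sigma\asymp\lambda^{-2}$, Schlag, Shubin
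and Wolff \cite{SSW} obtained $\lambda^{-2+\delta}$ in $d=2$. Chen \cite{Ch} obtained
$\lambda^{-2}/\log\frac1\lambda$ in $d=3$, together with the Boltzmann limit. The work of
Erd\H os, Salmhofer and Yau \cite{ESY} and of Black, Drogin and Hern\'andez \cite{BDH}
goes beyond the kinetic scale by a power of $\lambda$. For two-dimensional band matrices
and block models, superpolynomial bounds were proved in \cite{DYYY,TYY}. Lai and Yang
\cite{LY} recently reached $\exp(W^{1-\delta})$ for complex band matrices, for which
$\sigma\asymp W^2$. In the other direction, the preprint \cite{O2} states pure point
spectrum for the planar scalar model with uniform potentials at every disorder, without a
quantitative bound on the localization length.

We replace each random variable which has not yet been revealed by a complex constant. It
then acts as a probe in the sense of B\"uttiker \cite{Bu}, and the squared entries of the
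scattering matrix between the probes form an electrical network. Revealing a variable
eliminates a vertex of this network, up to an error of mean zero. We show that the network
stays close to a homogeneous conductor while the probes are thinned out, and we compute
the effect of the errors on its conductivity. In a volume of size \eqref{main} the local
estimates fail in many places, and these defects have to be removed at every scale. Once
the conductivity is a small power of $n$, a second argument shows that it loses a definite
amount at each further scale.

Several ingredients have predecessors. The martingale property of the Cauchy model, and
the quadratic drift of the squared Green's function, appear in Sabot's paper \cite{Sa}.
Section \ref{sec:order} adapts the analysis of randomized Gaussian elimination by Kyng and
Sachdeva \cite{KS}. Sections \ref{sec:order} and \ref{sec:defect} are close in spirit to
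the preprint \cite{O1} on $d\ge3$. That work also trades damping for randomness, controls
the inverse of a Laplacian and fourth moments of rows, and clears defects by revealing
sites around them. The counting of defects is that of multiscale analysis \cite{FS}.
Section \ref{sec:strong} uses a subadditive energy of the kind familiar from
homogenization \cite{AKM}. Our proof needs both the Cauchy law and large $n$; it does not
cover the scalar model at small disorder.

\section{Definition of the model and statement of the main theorem}

Fix $\lambda>0$. Let $\Omega_v$, $v\in\Z^2$, be independent matrices with the law of
$U^TU$, where $U$ is Haar distributed in $U(n)$, and put
\begin{equation}
H=H_0+V,\qquad V_v=-i\lambda(1+\Omega_v)(1-\Omega_v)^{-1}.
\end{equation}
Here $H_0$ is the hopping term, with symbol $\mathfrak e(p)=-2\cos p_1-2\cos p_2$. The
matrix $V_v$ is real symmetric, with density proportional to
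$\det(\lambda^2+V_v^2)^{-(n+1)/2}$, see \cite{Br}. We call the elements $x,y,z,w$ of
$\Z^2\times\{1,\dots,n\}$ \emph{channels}. The position of a channel is its lattice site.

The Drude conductivity at energy $E$ is
\begin{equation}
\sigma(E)=2n\lambda^2\int_{[-\pi,\pi]^2}
\frac{(\partial_1\mathfrak e(p))^2}{((\mathfrak e(p)-E)^2+\lambda^2)^2}\,
\frac{dp}{(2\pi)^2}.
\end{equation}
The \emph{localization length} $\ell(\psi)$ of a unit vector $\psi$ is the least $r\ge1$
such that some disc of radius $r$ carries half of $\sum_x|\psi(x)|^2$.

\begin{theorem}\label{thm}
Let $\lambda>0$, and let $I$ be a bounded interval. There is a constant $C$ such that the
following holds for all sufficiently large $n$. With probability one, the spectrum of $H$
in $I$ is pure point, the eigenvalues $E_\alpha\in I$ are simple, and the normalized
eigenfunctions $\psi_\alpha$ decay exponentially. Moreover, for every channel $x$,
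\begin{equation}\label{thmeq}
\E\sum_{E_\alpha\in I}|\psi_\alpha(x)|^2\,
\1\Big(\big|\log\ell(\psi_\alpha)-\pi\sigma(E_\alpha)\big|>\frac{Cn}{\log n}\Big)\le n^{-10}.
\end{equation}
\end{theorem}

Without the indicator, the left side of \eqref{thmeq} is the mass which the density of
states gives to $I$. By Lloyd's formula this equals
$\frac1\pi\int_I\Im(H_0-E-i\lambda)^{-1}_{xx}\,dE$, which is positive and independent of
$n$. The exceptional eigenfunctions thus form a fraction $O(n^{-10})$ of all
eigenfunctions in $I$.

Below, $n$ is large, and $c,C>0$ depend only on $\lambda$ and $I$.

\section{Proof of the main theorem}

Let $G=(H-E-i\eta)^{-1}$, with $n\times n$ blocks $G(v,v')$, and let
$\cN_x(E)=\lim_{\eta\downarrow0}\|G\delta_x\|^2\in(0,\infty]$. The theorem follows from two
estimates at a fixed energy $E\in I$. Their proofs occupy the rest of the paper.

\begin{lemma}\label{lower}
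With the sum taken over the channels at the origin,
$$\PP\Big(\sum\nolimits_x\cN_x(E)\le\exp\big(2\pi\sigma(E)-n^{1-c}\big)\Big)\le n^{-50}.$$
\end{lemma}

\begin{lemma}\label{upper}
With $\xi=\exp(\pi\sigma(E)+Cn/\log n)$,
$$\limsup_{\eta\downarrow0}\E\|G(0,v)\|^{1/8}\le n^Ce^{-|v|/\xi}.$$
\end{lemma}

We first record an a priori bound. Replace $\Omega_v$ by $\vartheta\Omega_v$ on some set of
sites. For $|\vartheta|=1$ the law of $H$ is unchanged. For $|\vartheta|<1$, $G$ is
holomorphic in $\vartheta$ with $\Im G\ge0$, and $\vartheta=0$ turns $V_v$ into
$-i\lambda$. If $F$ is holomorphic on the disc and $\Re F\ge0$, the mean value property of
$\Re F^{1/2}$ gives Kolmogorov's inequality
\begin{equation}\label{kolm}
\frac1{2\pi}\int_{|\vartheta|=1}|F|^{1/2}\,|d\vartheta|\le\sqrt2\,|F(0)|^{1/2}.
\end{equation}
Hence, uniformly in $\eta>0$,
\begin{equation}\label{apriori}
\E|G_{xx}|^{\pm1/2}\le C,\qquad
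\E\big[\|G(v,v')\|^{1/2}\,\big|\,V_{v''},\ v''\ne v,v'\big]\le Cn^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $\mu_x$ be the spectral measure of $\delta_x$. The vector $\phi=G\delta_x/G_{xx}$ does
not depend on the entry $V_{xx}$. Put $\Phi(E)=\lim_{\eta\downarrow0}\|\phi\|^2$. We use the
following facts on rank one perturbations \cite{SW}. The measure $\int\mu_x\,dV_{xx}$ is
Lebesgue measure. If $\Phi<\infty$ a.e.\ on $I$, then $\mu_x$ is pure point on $I$ for
a.e.\ $V_{xx}$. At an atom, $\mu_x(\{E\})=1/\Phi(E)$, and the eigenprojection of $\delta_x$
is proportional to the limit of $\phi$.

Given all other entries, $V_{xx}$ has a density proportional to $|V_{xx}-\zeta|^{-n-1}$
with $|\Im\zeta|\ge\lambda$. This density is at most $C\sqrt n$. Thus, for a random set $B$
of energies which does not depend on $V_{xx}$,
\begin{equation}\label{aver}
\E\mu_x(B)\le C\sqrt n\;\E|B|.
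\end{equation}

By Lemma \ref{upper}, \eqref{apriori}, the Schwarz inequality and Fatou's lemma, the
boundary value of $\phi$ satisfies
$$
\E\sum_ye^{|x-y|/4\xi}|\phi(y)|^{1/16}\le n^C\xi^2
$$
for a.e.\ $E\in I$. The same bound for small $\eta>0$ shows that $\Phi<\infty$. This gives
pure point spectrum and exponential decay. A multiple eigenvalue has an eigenfunction which
vanishes at $x$. It therefore lies in a countable set independent of $V_{xx}$, and by
\eqref{aver} it carries no mass of any $\mu_x$. So the eigenvalues are simple. Markov's
inequality and \eqref{aver} show that the eigenfunctions with
$\ell(\psi_\alpha)>n^2\xi(E_\alpha)$ contribute at most $n^{-20}$ to \eqref{thmeq}.

The law of $H$ is invariant under a common rotation of the orbitals at all sites. So
$\cN_x$ has the law of a nonnegative quadratic form with trace $\sum_x\cN_x$, evaluated on a
uniformly random unit vector. It is therefore at least $n^{-200}\sum_x\cN_x$, except with
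probability $n^{-50}$. Also $\Phi=\cN_x/|G_{xx}|^2$ for a.e.\ $E$. Lemma \ref{lower},
\eqref{apriori} and \eqref{aver} now give
\begin{equation}\label{atoms}
\E\sum_{E_\alpha\in I}|\psi_\alpha(x)|^2\,
\1\big(|\psi_\alpha(x)|^2\ge e^{-2\pi\sigma(E_\alpha)+2n^{1-c}}\big)\le n^{-20}.
\end{equation}
If $\log\ell(\psi_\alpha)\le\pi\sigma(E_\alpha)-2n^{1-c}$, a quarter of the mass of
$\psi_\alpha$ lies on channels $y$ which satisfy the inequality inside \eqref{atoms}. Insert
this mass into \eqref{thmeq}, and exchange $x$ and $y$ by invariance under translations and
permutations of orbitals. These eigenfunctions then contribute at most $4n^{-20}$.
\end{proof}

\section{Scattering matrices}\label{sec:scat}

Fix $E\in I$. The operator $s=(H_0-E+i\lambda)(H_0-E-i\lambda)^{-1}$ is symmetric and
unitary. Its kernel $s(v)$ decays exponentially, and
$\sigma:=\sigma(E)=\frac n2\sum_vv_1^2|s(v)|^2$. We realize $\Omega_v$ as
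$U_v^T\omega_vU_v$, with independent Haar matrices $U_v$ and diagonal matrices of
independent uniform phases $\omega_x$. Put $S_0=UsU^T$.

A \emph{configuration} is a finitely supported function $\zeta$ from the channels to the
closed unit disc. A channel is \emph{open} if $|\zeta_x|<1$, and \emph{closed} otherwise.
With $d_x=(1-|\zeta_x|^2)^{1/2}$, let
\begin{equation}\label{defS}
\cG=(1-S_0\zeta)^{-1}S_0,\qquad S=d\,\cG\,d-\bar\zeta\quad\text{on the open channels}.
\end{equation}
The inverses which we use exist almost surely. Suppose that $q=S_0p$, and that
$p_x=\zeta_xq_x$ on the closed channels. On the open channels put
\begin{equation}\label{ab}
\alpha=(p-\zeta q)/d,\qquad\beta=(q-\bar\zeta p)/d.
\end{equation}
Then $q=\cG d\alpha$ and $\beta=S\alpha$. Since $|\alpha|^2-|\beta|^2=|p|^2-|q|^2$, the
symmetric matrix $S$ is unitary. Thus $P_{xy}=|S_{xy}|^2$ is symmetric and stochastic. For
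real functions $f,g$, also regarded as diagonal matrices, we write
\begin{gather*}
a_x=1-P_{xx},\qquad \cL=1-P,\qquad
\cL(f,g)=\tfrac12\sum_{x,y}P_{xy}(f_x-f_y)(g_x-g_y),\\
J^f=SfS^*-f,\qquad b^f_x=J^f_{xx}=-(\cL f)_x,\qquad
e_x(f)=\sum_y|J^f_{xy}|^2=\sum_yP_{xy}(f_x-f_y)^2,
\end{gather*}
and $\cL(f)=\cL(f,f)$. Note that $J^fS=[S,f]$ and $(b_x^f)^2\le a_xe_x(f)$.

To \emph{move} an open channel $z$ by $\tau$, $|\tau|\le1$, is to replace $\zeta_z$ by
$(\zeta_z+\tau)/(1+\bar\zeta_z\tau)$. By \eqref{ab}, the new matrix is given by
\eqref{defS} with $(S,\tau\delta_z)$ in place of $(S_0,\zeta)$, up to a common phase in row
and column $z$. In particular,
\begin{equation}\label{move}
|S'_{zz}|=\Big|\frac{S_{zz}-\bar\tau}{1-\tau S_{zz}}\Big|,\qquad
P'_{zy}=\frac{a_z'}{a_z}P_{zy}=\frac{1-|\tau|^2}{|1-\tau S_{zz}|^2}P_{zy}\quad(y\ne z).
\end{equation}
To \emph{close} $z$ is to move it by a uniform phase. A random move is \emph{fair} if
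$\E\tau^k=0$ for all $k\ge1$, given the past. A fair move, followed by closing $z$ if it is
still open, has the same law as closing $z$. Hence any adapted sequence of fair moves which
starts from $\zeta=0$ and ends with a given set closed leaves independent uniform phases on
that set. We identify them with the $\omega_x$. We are therefore free to choose the order in
which the disorder is revealed.

When $z$ is closed, put $u=\tau/(1-\tau S_{zz})$. Then $\E u^k=0$ for $k\ge1$,
$\E|u|^2=1/a_z$, and $|u|\le2/a_z$.

\begin{lemma}\label{alg}
On closing $z$, one has for $x,y\ne z$
\begin{align}
S'_{xy}&=S_{xy}+uS_{xz}S_{zy},\label{S'}\\
J'_{xy}&=J_{xy}+uS_{xz}J_{zy}+\bar uJ_{xz}\bar S_{yz}+|u|^2S_{xz}b_z\bar S_{yz},\label{J'}\\
\cL'(f,h)&=\cL(f,h)-2\Re(u\Psi_z)-|u|^2b^f_zb^h_z,\qquad\Psi_z=(J^hfS)_{zz}.\label{L'}
\end{align}
Each row $\psi$ of $\cG d$ changes like a row of $S$, by $\psi'_y=\psi_y+u\psi_zS_{zy}$.
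The mean of $\cL'$ is the Schur complement of $\cL$ which eliminates $z$. Furthermore,
\begin{equation}\label{var}
\E\cL'(h)=\cL(h)-(b^h_z)^2/a_z,\qquad\operatorname{Var}\cL'(h)\le2e_z(h)^2/a_z.
\end{equation}
For a general fair move, $\E a'_z\le a_z$ and
\begin{equation}\label{fair}
\E\cL'(h)=\cL(h)-(1-\E a_z'/a_z)\,(b^h_z)^2/a_z.
\end{equation}
\end{lemma}

\begin{proof}
Closing $z$ imposes $\alpha_z=\tau\beta_z$. Thus $\alpha_z=u\sum_{y\ne z}S_{zy}\alpha_y$,
which gives the rule for rows. Likewise $\beta_z=\bar u\sum_{y\ne z}\bar S_{yz}\beta_y$. Let
$X$ be the map which extends $\beta$ by this value. The channel $z$ cancels in
$\la\beta,J^f\beta\ra=\sum f_x(|\alpha_x|^2-|\beta_x|^2)$, so $J'=X^*JX$. This is
\eqref{J'}. Summing its diagonal against $f-f_z$, and using $(J^hS)_{zz}=0$, gives
\eqref{L'} and the mean.

Since $\cL'(h)$ does not depend on $h_z$, we may compute its variance with the value of
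$h_z$ for which $b_z^h=0$. This value minimizes $e_z(h)$, and $|\Psi_z|\le e_z(h)$ when
$f=h$. For \eqref{fair}, close $z$ after the move, and note that $b_z/a_z$ is unchanged by
\eqref{move}. Finally, $a_z'/a_z\le\Re\frac{1+\tau S_{zz}}{1-\tau S_{zz}}$, which has mean
one.
\end{proof}

Two consequences will be used repeatedly. First, the rule for rows preserves
$\E\|\psi\|^2$. By linearity, when a set $B$ is closed,
\begin{equation}\label{mass}
\E\|\psi'-\psi\1_{B^c}\|^2=\|\psi\1_B\|^2 .
\end{equation}
Second, let $Q$ be a contraction on $\ell^2(B)$, and let $\zeta$ be obtained from $0$ by fair
moves. Then $\Re(1-Q\zeta)^{-1}\ge0$, and the law of $\zeta$ has the mean value property. The
proof of \eqref{kolm} and polarization give the \emph{Wegner bound}
\begin{equation}\label{weg}
\PP\big(\|(1-Q\zeta)^{-1}\|>t\big)\le C|B|^2t^{-1/2}.
\end{equation}

\section{Closing channels in random order}\label{sec:order}

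We fix $\kappa=10^{-3}$, $\gamma=10^{-6}$ and a small $\e>0$. The letter $N$ denotes a number
in $[n^\gamma/2,Cn]$, which will be the current conductivity, and
$$
\theta=N^{-1+2\kappa},\qquad\delta=N^{-1/2+2\kappa}.
$$
In Sections \ref{sec:order}--\ref{sec:loop}, $X\ls Y$ and $X=O(Y)$ mean
$|X|\le n^{C\e}Y$ with an absolute constant $C$. We take $\e$ so small that all these factors
are below $N^{\kappa/100}$. A quantity is \emph{negligible} if it is smaller than every power
of $1/n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has
negligible probability.

In this section the channels of a set $\cC$, of size polynomial in $n$, are closed in
uniformly random order. The index $s$ refers to an intermediate state, and $\cC_s$ is the
part of $\cC$ which is still open. We use Freedman's inequality \cite{Tr}: a martingale of
symmetric $D\times D$ matrices, with increments of norm at most $c$ and predictable quadratic
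variation at most $v$, ever moves by more than $t$ with probability at most
$2D\exp(-t^2/(2v+2ct/3))$.

Suppose that, up to a stopping time, closing $z$ next would change a quantity $X$ by at most
$c_z$, and in the mean by at most $\bar c_z$. Each of $q$ remaining channels is next with
probability $1/q$, and $\sum1/q\ls1$. Therefore
\begin{equation}\label{freed}
\sum_{z\in\cC_s}c_z^2\le c^2,\quad\sum_{z\in\cC_s}\bar c_z\le\bar c\quad\text{for all }s
\qquad\Longrightarrow\qquad\sup_s|X_s-X_0|\ls c+\bar c\quad\text{w.o.p.}
\end{equation}

For a finite set $\Gamma$ of open channels, let $\cL_\Gamma$ be the restriction of $\cL$ to
functions supported in $\Gamma$. Put $Y_x(\Gamma)=\sum_{y\in\Gamma\setminus x}P_{xy}^2$. We
call $\Gamma$ \emph{admissible} if its size is polynomial in $n$, if
$$
|S_{xx}|\le\tfrac14,\qquad P_{xy}\le50\theta,\qquad Y_x(\Gamma)\le2N^{-1+\kappa}
\qquad(x\ne y\text{ in }\Gamma),
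$$
and if for all $\mu$
\begin{equation}\label{H}
\la\mu,\cL_\Gamma^{-1}\mu\ra\le(1+N^{-1/10})\|\mu\|_2^2+N^{-1+\kappa/4}\|\mu\|_1^2 .
\end{equation}
Nothing is assumed about the channels outside $\Gamma$.

\begin{lemma}\label{elim}
Let $\Gamma$ be admissible, $\cC\subset\Gamma$, and $\Gamma'=\Gamma\setminus\cC$. Let $\cE$
be the initial value of $\cL_\Gamma$. W.o.p.\ the following hold for all $s$, on the open
part $\Gamma_s$ of $\Gamma$.
\begin{enumerate}
\item[(i)] $\cL_{\Gamma_s}$ is the Schur complement of $\cE+Z_s$ onto $\Gamma_s$, where $Z_s$
is symmetric and $|Z_s(f)|\ls\sqrt\theta\,\cE(f)$ for all $f$.
\item[(ii)] Each entry $S_{xy}$ has changed by $O(N^{-1/2+\kappa/2})$.
\item[(iii)] $Y_x(\Gamma_s)$ and $Y_x(\Gamma')$ have increased by at most
$O(N^{-1+\kappa/4})$.
\end{enumerate}
For a fixed open $x\notin\Gamma$, with probability at least $1-3n^{-\e}$, the final values
satisfy
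\begin{equation}\label{flatten}
Y'_x(\Gamma')\ls Y_x(\Gamma')+N^{-1/10}Y_x(\Gamma)+N^{-1+\kappa/4}a_x^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi_z$ be the difference between $\cL'$ and its mean when $z$ is closed, restricted to
$\Gamma_s\setminus z$. Let $Z_s$ be the sum of these matrices, extended by zero. Since Schur
complements can be taken successively, $\cL_{\Gamma_s}$ is that of $\cE+Z_s$. Stop when
$\pm Z_s\le N^{-1/5}\cE$ fails, or when one of the three pointwise bounds of admissibility
fails by a factor two. Until then $|u|\le2$.

By \eqref{J'}, $|\xi_zf(x)|\le C(|S_{xz}||J^f_{zx}|+P_{xz}|b_z^f|)$. Hence
$\|\xi_zf\|_2^2\le C\theta e_z(f)$ and $\|\xi_zf\|_1^2\le Ce_z(f)$. By \eqref{H}, for any
choice of the phases,
$$
\sum_z\la\xi_zf,\cE^{-1}\xi_zf\ra\le C\theta\sum_ze_z(f)\le C\theta\,\cE(f).
$$
Freedman's inequality for $\cE^{-1/2}Z_s\cE^{-1/2}$ gives (i). Since
$\sum_{z\ne x,y}P_{xz}P_{zy}\le(Y_xY_y)^{1/2}$, (ii) follows from \eqref{S'} and
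\eqref{freed}.

For $\mu$ on $\Gamma_s$ and any extension $f$ of $\mu$,
$\cE(f)\ge2\|\mu\|_2^2-\la\mu,\cE^{-1}\mu\ra$. A Schur complement is a minimum over
extensions, so \eqref{H} gives
\begin{equation}\label{expand}
\la\mu,P\mu\ra\le2N^{-1/10}\|\mu\|_2^2+N^{-1+\kappa/4}\|\mu\|_1^2 .
\end{equation}
Now let $\mu_y=P_{xy}$ on $\Gamma_s\setminus x$, and expand $|S'_{xy}|^4$. Apart from the loss
of the term $y=z$, the increment of either sum in (iii) has two parts. One is linear in $u$
and equals $4\Re(uS_{xz}\sum_yS_{zy}\mu_y\bar S_{xy})$. The other is at most
$C\mu_z(P\mu)_z+C\theta\mu_z^2$. By \eqref{expand},
\begin{equation}\label{Ydrift}
\sum_z\bar c_z\le CN^{-1/10}Y_x(\Gamma_s)+CN^{-1+\kappa/4}a_x^2 .
\end{equation}
For $x\in\Gamma_s$, unitarity gives $\sum c_z^2\le C\theta^2Y_x(\Gamma_s)$. So (iii) follows
from \eqref{freed}. By (i)--(iii), w.o.p.\ we never stop.

The bound \eqref{Ydrift} holds for $x\notin\Gamma$ too. As $a_x$ is a supermartingale, it
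grows by a factor $n^\e$ with probability at most $n^{-\e}$. Stop when it does. Sum
\eqref{Ydrift} in expectation, first for $Y_x(\Gamma_s)$ and then for $Y_x(\Gamma')$.
Markov's inequality then gives \eqref{flatten}.
\end{proof}

\section{The multiscale scheme}\label{sec:scheme}

Let $T=1000\log n$. We construct random fields $\zeta^0=0,\zeta^1,\dots$ on all channels,
with open sets $A_0\supset A_1\supset\cdots$. Let $\rho_j$ be the mean number of channels of
$A_j$ per unit area. For a finite set $\Lambda$ of sites, $\cG^\Lambda$ and $S^\Lambda$ refer
to the configuration $\zeta^j\1_\Lambda$.

Stage $j$ has a conductivity $\sigma_j$, defined below, and deterministic parameters
$N,\bar\rho,\ell,k$. At stage $0$ they are $\sigma,n,1,|s(\cdot)|^2$. At stage $j+1$ they are
given by $t=T$ in
\begin{equation}\label{par}
N=\sigma_j,\qquad\bar\rho=e^{-t}\rho_j,\qquad\ell^2=N/\bar\rho,\qquad
k=(1-\ell^2\Delta)^{-1}m,
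\end{equation}
where $m$ is the Gaussian density on $\mathbb R^2$ of width $\ell/n$. The reference kernel
is $K_{xy}=k(x-y)/\bar\rho\ls1/N$.

We tile $\Z^2$ by \emph{cells} of side in $[\ell,3\ell)$, and by \emph{blocks} of side
$R\in[n^3\ell,3n^3\ell)$. The sides are powers of $3$, and one cell and one block are centred
at $0$. A \emph{box} is a square of $9\times9$ blocks. For a square $\Lambda$, let
$\Lambda^-$ be the concentric square of one third the side.

We need two counters. Let $i_0=1$. If $i_j\ge N_j^{1/10}$, the step $j\to j+1$ is a
\emph{reset step} and $i_{j+1}=1$. Otherwise $i_{j+1}=i_j+1$. Let
$i_j(x,y)=1+\#\{j'<j:|x-y|\le n^\e\ell_{j'}\}$.

\begin{definition}
A box $\Lambda$ is \emph{good} at stage $j$ if $S=S^\Lambda$ has the following properties.
Here $x\ne y$ range over $A_j\cap\Lambda^-$, and cells lie in $\Lambda^-$.
\begin{enumerate}
\item[(G1)] $\|\1_{\Lambda^-}\cG^\Lambda\1_{\Lambda^c}\|\le e^{-n^2}$ and
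$\sum_{|w-x|>n^\e\ell}P_{xw}\le\exp(-n^{\e/2})$.
\item[(G2)] $|S_{xx}|\le i_j\sqrt\theta$, \ $|S_{xy}|\le i_j(x,y)\sqrt\theta$, \
$i_j(x,y)\le6$, \ and $Y_x(A_j\cap\Lambda)\le N^{-1+\kappa}$.
\item[(G3)] $\|P-K\|\le\delta$ as an operator on $\ell^2(A_j\cap\Lambda^-)$.
\item[(G4)] Each cell has between $n^{-\e}N$ and $n^\e N$ open channels. If $|f|\le1$,
$|\nabla f|\le1/\ell$, and $f$ is supported in a subsquare of $\Lambda^-$ of side $10\ell$,
then $|\sum_{A_j}f-\bar\rho\sum_{\Z^2}f|\le\delta N$ and $|Kf(x)-k*f(x)|\le\delta$.
\item[(G5)] For adjacent cells $Q,Q'$ and all $f$,
$$\sum_{x\in Q,y\in Q'}P_{xy}(f_x-f_y)^2\ge n^{-\e}\min_c\sum_{x\in Q\cup Q'}(f_x-c)^2 .$$
\end{enumerate}
\end{definition}

For a function $h$ put $W_{xy}=S_{xy}J^h_{yx}$. Take $h$ linear on $\Lambda^-$, vanishing at
its centre, and zero elsewhere. Consider the sums over the open channels of the central block,
\begin{equation}\label{obs}
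\sum_x\tfrac12e_x(h),\qquad
\sum_x\Big(\tfrac12e_x(h)-(b_x^h)^2-\sum_{y\in\Lambda^-\setminus x}|W_{xy}|^2\Big),
\end{equation}
and set them equal to zero if $\Lambda$ is bad. The construction below is invariant under
the symmetries of the grid of blocks. So the means of \eqref{obs} have the form
$\sigma_jR^2|\nabla h|^2$ and $\sigma_j^\sharp R^2|\nabla h|^2$. This defines $\sigma_j$ and
$\sigma_j^\sharp$.

\subsection*{The step $j\to j+1$}
An open channel is \emph{eligible} if all boxes within distance $n^{13}\ell$ of it are good.
Ineligible channels are closed. For eligible $x$ let $\tau_x=0$, except at reset steps, where
$\tau_x=\bar S^\Lambda_{xx}$ for the box $\Lambda$ centred at the block of $x$. With
probability $e^{-T}$, $x$ \emph{survives} and is moved by $\tau_x$. Otherwise it is moved by a
phase with density $(1-e^{-T}\Pi_x)/(1-e^{-T})$ relative to the uniform law, where $\Pi_x$ is
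the Poisson kernel at $\tau_x$. These moves are made independently, and they are fair. The
resets keep the diagonal of $S$ small, see \eqref{move}. By (G2), $|\tau_x|\le N^{-0.39}$.

We generate the moves from i.i.d.\ variables attached to the sites. By induction,
$\zeta^j_x$ depends only on these variables and on the $U_v$ within distance $R_j$. Boxes at
distance greater than $2R_j$ are therefore independent. Also, $A_j$ is contained in a
Bernoulli set of parameter $e^{-jT}$.

\begin{proposition}\label{RG}
There is a first stage $j_*$ with $\sigma_{j_*}\le n^\gamma$, and
$|j_*T-2\pi\sigma|\le n^{1-c}$. For $j\le j_*$, a box is bad with probability at most
$n^{-4000}$, and $\rho_j\ge(1-n^{-1000})ne^{-jT}$.
\end{proposition}

The proof is by induction on $j$, and ends in Section \ref{sec:loop}. We assume throughout
that $jT\le Cn$, which is confirmed there.

\subsection*{Stage $0$}
Every box is good w.o.p. Indeed, the blocks of $S_0$ are $s(v-v')U_vU_{v'}^T$, so (G1) and
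(G4) are immediate. A function of Haar matrices with Hilbert--Schmidt Lipschitz constant $a$
deviates from its mean by $t$ with probability at most $2e^{-cnt^2/a^2}$, see \cite{Me}. This
gives (G2).

For (G3), let $Q=U_vU_{v'}^T$. The matrix $\E|Q_{xy}|^2$ differs from the constant matrix
$1/n$ by $O(1/n)$ in norm. Every unit vector is a sum of $O(1)$ vectors $f$ with
$\|f\|_\infty^2\le C/|\operatorname{supp}f|$, obtained by grouping its ordered entries
dyadically. For two such vectors with supports of size $q'\le q$, the function $\Tr(fQgQ^*)$
has Lipschitz constant $Cq^{-1/2}$. A sufficiently fine net of such pairs has $n^{Cq}$
elements. Hence $\|(|Q_{xy}|^2-1/n)\|\ls n^{-1/2}$ w.o.p., which gives (G3).

Finally, $(|Q_{xy}|^2)$ is doubly stochastic. So the same bound gives (G5), because
$|s(v)|\ge c$ for $|v|=1$. To see the latter, let $G_0=(H_0-E-i\lambda)^{-1}$. If $s(v)$
vanished for $|v|=1$, then $-1/G_0(0,0)=E+i\lambda$. But $\Im(-1/G_0(0,0))>\lambda$.

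\section{Removal of a defect}\label{sec:defect}

Fix a stage $j$ and $t\in[T,3T]$. Let $\ell'$ be the length given by \eqref{par}. Let
$\Lambda$ be a square of blocks with side between $9n^3\ell'$ and $n^{1600}R$. We call
$\zeta^j$ \emph{regular} in $\Lambda$ if:
\begin{enumerate}
\item[(R1)] the bad boxes in $\Lambda$ lie in one square of side $100R$, the \emph{defect};
\item[(R2)] every block has at most $n^9$ open channels, and $\|\cG^B\|\le\exp(n^{3/2})$ for
every square of blocks $B\subset\Lambda$;
\item[(R3)] on every square of $n^{17}\times n^{17}$ blocks, the averages per unit area of
the number of open channels and of \eqref{obs} differ from their means by at most
$n^{-10}\rho_j$ and $n^{-10}N|\nabla h|^2$, respectively.
\end{enumerate}
Conditions (R2) and (R3) hold w.o.p. This follows from the Bernoulli domination, from
\eqref{weg} with $|B|\le e^{Cn}$, and from Hoeffding's inequality for finitely dependent
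variables.

Assume regularity, and work with $\zeta^j\1_\Lambda$. Choose concentric squares of blocks
$\Lambda^-\subset\Lambda_2\subset\Lambda_1\subset\Lambda$, with margins of at least $1/100$
of the side of $\Lambda$. We choose them so that the defect lies inside $\Lambda_2$ or
outside $\Lambda_1$, with the same margin.

For $B\subset\Lambda$ we have $\cG=\cG^B+\cG^B\zeta\1_{B^c}\cG$. If $B$ is a good box, the
rows of $S$ and $S^B$ in $B^-$ thus agree up to $e^{-n^2/2}$, and we do not distinguish them.
Iterate this identity $100$ times from a channel near $\Lambda_1$. For $B$ use the box
centred at the current block if it is good, and otherwise a square of side about $200R$
centred at the defect. At least $50$ steps gain the factor $e^{-n^2}$ of (G1), and each step
costs at most $\exp(Cn^{3/2})$. Jumps which end farther than $R$ from $B$ contribute
$e^{-cn^3}$, by the decay of $s$. Hence
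\begin{equation}\label{chain}
\|\1_x\cG\1_{\{y:|y-x|>10^5R\}}\|\le e^{-40n^2}.
\end{equation}

\subsection*{Resets}
Let $A'$ contain each eligible channel independently with probability $e^{-t}$. W.o.p.\ no
disc of radius $n^{14}\ell$ contains more than $\log^2n$ channels of $A'$. At a reset step we
first move all channels of $A'$. Expand \eqref{defS} in a Neumann series in the $\tau_x$, and
use (G1) and (G2). In the good region near $\Lambda_1$, the off-diagonal entries change by
$O(N^{-1.2})$, and the new diagonal entries on $A'$ are $O(N^{-1.2})$. The range in (G1)
grows to at most $r:=n^{2\e}\ell$. Each row changes off the diagonal by $O(N^{-0.7})$ in
$\ell^2$. So (G2)--(G5) persist up to factors $1+o(1)$.

At a reset step, the phases of the other channels have densities $1+O(e^{-T})$. We only use
resets with $t=T$ and with at most $n^{70}e^T$ open channels in $\Lambda$. The joint density
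is then within $n^{-400}$ of $1$ in $L^2$. Events which hold w.o.p.\ for uniform phases
therefore hold w.o.p.\ for the true law. From now on the phases are uniform.

\subsection*{The good region}
Let $O$ be a square or a square annulus of cells on which (G1)--(G5) hold, and which extends
beyond $\Lambda_1$. Let $\cL^O$ be the part of the form $\cL$ which comes from pairs in $O$.
For $g$ supported in $\Lambda_1$, let $\bar g$ be the bilinear interpolation of its cell
averages. We extend $\bar g$ into the hole of $O$ with comparable Dirichlet integral. By (G4)
and (G5), and because resistances in a planar grid are logarithmic,
\begin{equation}\label{coer}
\|g-\bar g\|_{\ell^2(O)}^2+N\|\nabla\bar g\|_{L^2}^2+N\|\bar g\|_\infty^2\ls\cL^O(g).
\end{equation}
Let $\|\cdot\|_*$ be the $L^2$ norm of the supremum over discs of radius $10r$.

\begin{lemma}\label{good}
(i) Let $\mu$ be supported in $O$, at distance greater than $r$ from its hole. Then
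$$\la\mu,g\ra^2\le\big((1+O(\delta))\|\mu\|_2^2+O(N^{-1})\|\mu\|_1^2\big)\cL^O(g).$$
(ii) Let $\varphi$ be smooth, with $\nabla\varphi$ supported at distance greater than $10r$
from $O^c$. Up to a negligible multiple of $\|g\|_2\|\varphi\|_\infty$,
$$
\Big|\cL(g,\varphi)-\sigma_j\int\nabla\bar g\cdot\nabla\varphi\Big|
\ls\big(N\cL^O(g)\big)^{1/2}\big(\delta\|\nabla\varphi\|_*+\ell\|\nabla^2\varphi\|_*\big).
$$
(iii) $\sigma_j=(1+O(\delta))N$ and $\sigma_j^\sharp=\sigma_j+O(N^{4\kappa})$.
\end{lemma}

\begin{proof}
Write $\cL^O=1-\tilde P$ on functions supported in $O\cap\Lambda_1$. Then
$(\cL^O)^{-1}=1+\tilde P+\tilde P(\cL^O)^{-1}\tilde P$. By (G1) and (G3),
$\|\tilde P\mu-K\mu\|_2\ls\delta\|\mu\|_2$. Also $\|\tilde P\mu\|_1\le\|\mu\|_1$ and
$\|K\mu\|_2^2\ls\|\mu\|_1^2/N$. By \eqref{coer},
$\la\nu,(\cL^O)^{-1}\nu\ra\ls\|\nu\|_2^2+\|\nu\|_1^2/N$ for every $\nu$. This proves (i).

For (ii), fix a cell $Q$. Subtract from $\varphi$ its value at the centre of $Q$, and cut it
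off at distance $2r$. By (G1), (G3) and (G4) we may replace $P\varphi$ by $k*\varphi$. Since
$k$ is even,
\begin{equation}\label{drift}
\|\cL\varphi\|_{\ell^2(Q)}\ls\sqrt N\big(\delta\ell\sup|\nabla\varphi|
+\ell^2\sup|\nabla^2\varphi|\big),
\end{equation}
with local suprema. This bounds $\cL(g-\bar g,\varphi)$.

In $\cL(\bar g,\varphi)$, insert a Lipschitz partition of unity at scale $\ell$, subtract
local constants from $\bar g$ and $\varphi$, and multiply out. Each term has the form
$\la f_1,Pf_2\ra$. By (G3) and (G4) it equals $\bar\rho\sum f_1\,k*f_2$, up to $O(\delta N)$
times the product of the norms $\|f_i\|_\infty+\ell\|\nabla f_i\|_\infty$. The main terms add
up to
$$
\tfrac12\bar\rho\sum_{v,v'}k(v-v')(\bar g(v)-\bar g(v'))(\varphi(v)-\varphi(v')).
$$
Since $\frac12\bar\rho\sum k(v)\,v\otimes v=(1+O(n^{-2}))N$, Taylor's formula for $\varphi$
gives (ii) with $N$ in place of $\sigma_j$. The same computation for linear functions gives
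the first claim of (iii). The second follows from \eqref{drift} and (G2).
\end{proof}

\begin{lemma}\label{heal}
Suppose that the defect lies in $\Lambda_2$. W.o.p.\ one can close, in an adapted order, all
channels of a square $B$ of side at most $n^{12}\ell$ around it, with the following result.
The set $\Gamma$ of open channels in $\Lambda_1\setminus B$ is admissible. Its rows at
distance greater than $r$ from $B$ have changed by at most $\exp(-n^{\e/3})$.
\end{lemma}

\begin{proof}
Let $B_0$ be a square of cells of side about $200R$, centred at the defect. Obtain $B_i$ from
$B_{i-1}$ by adding a layer of cells of width about $10r$. Let $\Gamma_i$ be the set of open
channels in $\Lambda_1\setminus B_i$. By (G2) and Lemma \ref{good}(i), $\Gamma_0$ is
admissible. The $i$-th \emph{push} closes $\Gamma_{i-1}\setminus\Gamma_i$ in random order.
The at most $n^{10}$ open channels of $B_0$ will be closed in a fixed order, at most one
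between two pushes.

At the end of any operation, the closed set is one of polynomially many sets. By \eqref{weg}
and (G1), w.o.p.\ the rows at distance greater than $r$ from it have changed by at most
$\exp(-n^{\e/3})$. In particular, the rows in $\Gamma_i$ still satisfy (G2) before push $i$.

Suppose that $\Gamma_{i-1}$ is admissible before push $i$. By Lemma \ref{elim}(ii),(iii), the
bounds of (G2) hold on $\Gamma_i$ afterwards, up to factors $1+o(1)$. Let $O$ consist of the
cells at distance greater than $5r$ from $B_{i-1}$. Then $\cE\ge\cL^O$. So Lemmas
\ref{elim}(i) and \ref{good}(i) give \eqref{H} for $\Gamma_i$, with the better constants
$1+O(\delta)$ and $O(1/N)$. Thus errors do not accumulate from one push to the next.

Let $z$ be the next channel of $B_0$. We close it after push $i$ if
\begin{equation}\label{ripe}
Y_z(\Gamma_i)\le N^{-1+\kappa}a_z^2\qquad\text{or}\qquad a_z\le\exp(-\log^2n).
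\end{equation}
In the second case, the change \eqref{S'} has norm $|u|a_z$, with mean at most $\sqrt{a_z}$.
It is negligible w.o.p.

In the first case, let $\mu_x=P_{xz}/a_z$ on $\Gamma_i$. Then $\|\mu\|_1\le1$ and
$\|\mu\|_2^2\le N^{-1+\kappa}$. The entries change by at most
$2\sqrt{\mu_x\mu_y}=o(\sqrt\theta)$, and $Y_x(\Gamma_i)^{1/4}$ changes by at most
$2\|\mu\|_2$. For $f$ supported in $\Gamma_i$, the quantity
$(2\cL(f))^{1/2}=\|[S,f]\|_\HS$ changes by at most $C(\sum\mu_xf_x^2)^{1/2}$. Applying
\eqref{H} to $\mu f$, and the Schwarz inequality, we find
$$
\sum\mu_xf_x^2\le\big(2\|\mu\|_\infty+N^{-1+\kappa/4}\big)\cL(f)\le3N^{-1/2+\kappa/2}\cL(f).
$$
So $\cL_{\Gamma_i}$ changes by a factor $1+O(N^{-1/5})$. In both cases $\Gamma_i$ remains
admissible.

It remains to see that \eqref{ripe} occurs. By \eqref{flatten}, with conditional probability
at least $1-3n^{-\e}$, a push replaces $Y=Y_z(\Gamma_{i-1})$ by at most
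$$
N^{-1/20}Y+N^{-1+\kappa/2}a_z^2+\exp(-n^{\e/3}).
$$
If \eqref{ripe} failed before the push, this is at most $N^{-\kappa/3}Y$. Failure of
\eqref{ripe} also forces $Y\ge N^{-1}\exp(-2\log^2n)$. So \eqref{ripe} must hold during any
run of $\log^2n$ such pushes, and w.o.p.\ such a run occurs within $n$ pushes. At most
$n^{11}$ pushes are needed in total.
\end{proof}

All channels closed in Lemma \ref{heal} are ineligible. If there is no defect in $\Lambda_2$,
we let $\Gamma$ be the set of all open channels in $\Lambda_1$, which is admissible.

The channels changed by the resets and by Lemma \ref{heal} form clusters of diameter at most
$3n^{12}\ell$, at mutual distances greater than $10^6R$. By \eqref{chain}, $\cG$ is block
diagonal on these clusters up to $e^{-39n^2}$. By \eqref{weg}, the new $\cG$ has norm at most
$\exp(Cn^{3/2})$ w.o.p. The resolvent identity therefore gives, for the new configuration,
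\begin{equation}\label{chain2}
\|\1_x\cG\1_{\{y:|y-x|>n^{14}\ell\}}\|\le e^{-30n^2}\qquad(x\in\Lambda_2).
\end{equation}

\section{The induction step}\label{sec:step}

We continue in the setting of Section \ref{sec:defect}. Now $\bar\rho,k,m,K$ are the new
quantities \eqref{par}. We condition on $A'$, and close
$\cC=(\Gamma\cap\Lambda_2)\setminus A'$ in random order. Lemma \ref{elim} applies.

\begin{proposition}\label{step}
W.o.p.\ the final matrix satisfies (G3)--(G5) and the second part of (G1) in $\Lambda^-$,
with the parameters \eqref{par}. The rows of $\cG d$ in $\Lambda^-$ have norm at most
$e^{-4n^2}$ outside $\Lambda_2$.
\end{proposition}

\subsection{Sampling}
Let $\Xi=\sum_{y\in A'}\delta_y-\bar\rho\,dv$, and take a square of side $O(\ell')$ in
$\Lambda_1$. By (R1), (R3) and Bernstein's inequality, the Fourier coefficients of $\Xi$ on
this square, with index up to $n^4$, are $O(\sqrt N)$ w.o.p. Approximate a function $f$
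supported in the square by its Fej\'er mean. The Schwarz inequality in the frequency gives,
simultaneously for all such $f$,
\begin{equation}\label{sample}
\Big|\int f\,d\Xi\Big|\ls\sqrt N\big(\|f\|_\infty+\|\nabla f\|_{L^2}\big)
+n^{-3}\ell'\|\nabla f\|_\infty .
\end{equation}
The same holds with the weight $NK_{xy}$ in $\Xi$, for every $x\in\Gamma$. Bernstein's
inequality also controls the numbers of channels in cells. This proves (G4). It shows too that
discs of radius $O(\ell'/n)$ contain $O(1)$ channels of $A'$.

\subsection{Almost harmonic extensions}
Let $f$ be a function on $A'$, supported in a disc of radius $n^{2\e}\ell'$ centred in
$\Lambda_2$, with $\|f\|_2=1$. The function $\varphi=Kf$ on $\mathbb R^2$ satisfies
\begin{gather}
-\sigma_j\Delta\varphi=\sum_{y\in A'}f_y\,m(\cdot-y)-\bar\rho\varphi,\label{pde}\\
\|\varphi\|_\infty+\|\nabla\varphi\|_*\ls N^{-1/2},\qquad
\|\nabla^i\varphi\|_\infty\ls N^{-1/2}(n/\ell')^i.\notag
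\end{gather}
Cut $\varphi$ off at distance $2n^{2\e}\ell'$ from the centre, where it is negligible. Then
modify it within $n^{13}\ell$ of the defect, so that it is constant within half that
distance. Call the result $\tilde\varphi$. These changes contribute errors $O(n^{-100})$
below. Put
$$
\nu=(f-\tilde\varphi)\1_{A'},\qquad F=\tilde\varphi+\nu .
$$
Then $F$ extends $f$ to $\Gamma$, and $\|\nu\|_2\ls1$. For other normalizations of $f$ we
define $F$ by linearity.

\begin{lemma}\label{harm}
Before $\cC$ is closed, for all $g$ supported in $\Gamma$,
$$
|\cL(g,F)-\la g,\nu\ra|\ls\delta\,\cL(g)^{1/2},\qquad|\cL(F)-\la f,\nu\ra|\ls\sqrt\theta .
$$
\end{lemma}

\begin{proof}
Normalize $\cL(g)=1$. By \eqref{H}, $\|g\|_2$ is polynomially bounded. We have
$\cL(g,F)-\la g,\nu\ra=\cL(g,\tilde\varphi)-\la Pg,\nu\ra$. For $y\in A'$, (G2) bounds
$P(g-\bar g)(y)$ by $O(\sqrt\theta)$ times the $\ell^2$ norm of $g-\bar g$ near $y$. The
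oscillation of $\bar g$ within distance $O(\ell'/n)$ of $y$ is at most $O(1)$ times the $L^2$
norm of $\nabla\bar g$ there. These neighbourhoods overlap $O(1)$ times, so \eqref{coer}
gives $\|Pg-m*\bar g\|_{\ell^2(A')}\ls\sqrt\theta$. By \eqref{pde},
$$
\sigma_j\int\nabla\bar g\cdot\nabla\varphi-\sum_{y\in A'}(f_y-\varphi(y))\,m*\bar g(y)
=\int\varphi\,(m*\bar g)\,d\Xi+\bar\rho\int\varphi\,(m*\bar g-\bar g).
$$
The right side is $O(N^{-1/2})$, by \eqref{sample} and \eqref{coer}. Therefore
\begin{equation}\label{resid}
\cL(g,F)-\la g,\nu\ra
=\Big[\cL(g,\tilde\varphi)-\sigma_j\int\nabla\bar g\cdot\nabla\tilde\varphi\Big]+O(\sqrt\theta).
\end{equation}
By Lemma \ref{good}(ii), the bracket is $O(\delta)$.

The derivation of \eqref{resid} applies equally to $g=F$, with $\tilde\varphi$ in place of
$\bar g$. In that case the bracket is $O(n^{-3})$. Indeed,
$\cL(\nu,\tilde\varphi)=O(n^{-100})$, and (R3) evaluates $\cL(\tilde\varphi)$, because
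$\nabla\varphi$ is almost constant on the squares which occur there.
\end{proof}

Let $\hat F$ minimize $\cE+Z_s$ among the functions equal to $F$ off $\cC$. By Lemmas
\ref{harm} and \ref{elim}(i), $\cE(F-\hat F)\ls\delta^2$. Since $\cL_s\hat F=0$ on $\cC_s$,
and $\|\cL_sg\|_2^2\le2\cL_s(g)$, we obtain
\begin{equation}\label{almost}
\|b^F\|_{\ell^2(\cC_s)}\ls\delta\|f\|_2,\qquad\cL_s(F)\ls\|f\|_2^2 .
\end{equation}
If $f$ is centred in $\Lambda^-$, the final form is $(\cE+Z)(F)-(\cE+Z)(F-\hat F)$. Hence
\begin{equation}\label{final}
\la f,Pf\ra=\la f,Kf\ra+O(\sqrt\theta)\|f\|_2^2 .
\end{equation}
The old error $\delta$ enters \eqref{final} only quadratically. This is what closes the
induction.

Now let $0\le f\le1$, so that $\|f\|_2\ls\sqrt N$ and $0\le F\le1+o(1)$. For $x\in\Gamma_s$,
apply \eqref{freed} to $PF(x)=F_x+b_x^F$. By \eqref{J'} and \eqref{almost},
$\sum c_z^2\ls\theta$ and $\sum\bar c_z\ls Y_x^{1/2}\delta\sqrt N$. So w.o.p.
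\begin{equation}\label{row}
|P_sF(x)-Kf(x)|\le N^{-2/5}\qquad\text{for all }s.
\end{equation}

\subsection{Decay}
Let $r_1=n^{\e/10}\ell'$ and $x\in\Gamma\cap\Lambda_2$. In \eqref{row}, take for $f$ the
indicator of the disc of radius $r_1$ around $x$. Then $Kf(x)=1+o(1)$, and $F=o(1)$ outside
the disc of radius $2r_1$. Thus, at all times,
\begin{equation}\label{bulk}
\sum_{|y-x|>2r_1}P_{xy}=o(1).
\end{equation}
We improve this to exponential decay. Define a metric and a potential by
$$
\varrho_{xy}=\min\Big(\frac{|x-y|}{n^{\e/5}\ell'},10n^2\Big),\qquad
\cM_x=\sum_yP_{xy}\phi(\varrho_{xy}),\qquad\cM=\sum_{x\in\Gamma_s\cap\Lambda_2}\cM_x,
$$
where $\phi(\varrho)=\varrho^pe^\varrho$ and $p$ is a large fixed integer. By \eqref{chain2},
initially $\cM\le n^{C-p}$. Stop when $\cM>1/n$.

Let $\varrho_1\ge\varrho_2$. If $\varrho_2\le2n^{-\e/10}$, then
$\phi(\varrho_1+\varrho_2)\le2\phi(\varrho_1)+n^{-\e p/30}$ for large $n$. In general,
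$\phi(\varrho_1+\varrho_2)\le C_p(\phi(\varrho_1)+\phi(\varrho_2)+\phi(\varrho_1)\phi(\varrho_2))$.
Use the second bound only when the first does not apply. Then \eqref{bulk} and $\cM_z\le1/n$
absorb $C_p$. So closing $z$ increases $\cM$ in the mean by at most
$$
2\sum_{x,y}P_{xz}P_{zy}\phi(\varrho_{xz}+\varrho_{zy})\le C(\cM_z+n^{-\e p/30}),
$$
with $C$ independent of $p$. Since $\prod_{q\le|\cC|}(1+C/q)\le n^C$, the stopped value of
$\cM$ has mean at most $n^{C-\e p/30}$. As $p$ is arbitrary, $\cM\le1/n$ throughout, w.o.p.
This gives the second part of (G1).

It also gives $\sum_yP_{zy}e^{\varrho_{zy}}\le3$. Let $\psi$ be the row of $\cG d$ at any
channel $x$ of $\Lambda^-$, open or closed. Initially
$\sum_y|\psi_y|^2e^{\varrho_{xy}}\le\exp(Cn^{3/2})$, by \eqref{chain2}. The mean of this sum
grows at most by a factor $1+C/q$ per step. Markov's inequality and a union bound over the
$e^{Cn}$ channels show that it stays below $e^{n^2}$ w.o.p. This proves the last assertion of
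Proposition \ref{step}.

Now (G3) follows from \eqref{final}, since $P-K$ has range $n^\e\ell'$ up to negligible
terms. For (G5), subtract from $f$ its mean over $Q\cup Q'$ and expand the square. We may
replace $P$ by $K$ with an error $o(1)\|f\|_2^2$. For the mixed term this follows from (G3),
and for the squares from \eqref{row} applied to $\1_Q$ and $\1_{Q'}$. Since $K\ge c/N$ on
$Q\times Q'$, and each cell has at least $cN$ channels, (G5) follows. Proposition \ref{step}
is proved.

\subsection{The probability of a bad box}
Let $t=T$, and let $\Lambda$ be a box of stage $j+1$. Close the remaining non-survivors in
$\Lambda\setminus\Lambda_2$. By Proposition \ref{step} and \eqref{weg}, this changes the rows
in $\Lambda^-$ by at most $e^{-3n^2}$ w.o.p. So (G1) and (G3)--(G5) hold at stage $j+1$.

By Lemma \ref{elim}(ii), the entries between survivors change by $o(\sqrt\theta)$. They were
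negligible if $|x-y|>n^\e\ell$, up to the effect of the resets. This gives the bounds on
entries in (G2). Initially $Y_x(\Gamma')\ls\theta^2$, because only $O(1)$ survivors are within
range of $x$. So Lemma \ref{elim}(iii) gives the bound on $Y_x$.

Up to negligible events, $\Lambda$ can thus be bad only if (R1) fails, or if it contains two
open channels within distance $n^\e\ell_{j-5}$. By independence, the first event has
probability at most $Cn^{2000}n^{-8000}$. By the Bernoulli domination, the second has
probability at most $n^{20}e^{-6T}$. This proves the bound $n^{-4000}$ at stage $j+1$. That
bound and (R2) also show that the ineligible channels form a fraction at most $n^{-3000}$ of
$A_j$. This gives the claim on $\rho_j$.

\section{The weak localization correction}\label{sec:loop}

\begin{lemma}\label{loop}
For every step, $|\sigma_{j+1}-\sigma_j|\ls N^{4\kappa}$. If $j\ge2$ and there is no reset
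between stages $j-2$ and $j+1$, then
$$
\sigma_{j+1}^\sharp-\sigma_j^\sharp=-\frac T{2\pi}+O(N^{-1/5}).
$$
\end{lemma}

Lemma \ref{loop} completes the proof of Proposition \ref{RG}. There are about $N^{1/10}$
steps between two resets, and the second estimate applies to all but three of them. By Lemma
\ref{good}(iii), $\sigma_j$ decreases over such a period by $(1+O(N^{-1/20}))T/2\pi$ per
step.

\begin{proof}[Proof of Lemma \ref{loop}]
Let $h(v)=Lh_0(v/L)$, with $L=n^{30}\ell_{j+1}$ and a fixed nonzero
$h_0\in C_c^\infty(\mathbb R^2)$. Write $J=J^h$, $b=b^h$ and $e_x=e_x(h)$. Take a square
$\Lambda$ of side $O(L)$ such that $\Lambda^-$ contains the support of $h$, with a margin.
With probability at least $1-n^{-700}$, the stages $j-2,\dots,j+1$ are regular in $\Lambda$
and have no defect. At each of them, (R3) then shows that
$$
\cL(h)\qquad\text{and}\qquad\cL^\sharp:=\cL(h)-\|b\|_2^2-\sum_{x\ne y}|W_{xy}|^2
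$$
equal $\int|\nabla h|^2$ times the corresponding conductivities $\sigma$ and
$\sigma^\sharp$, up to $O(n^{-3}L^2)$. We condition on this event at the stage from which we
start. Its failure at later stages does not affect expectations, since by Proposition
\ref{step} all quantities below are at most $n^{10}L^2$ w.o.p., and they are always
polynomially bounded.

\smallskip\noindent\emph{1. The crude bound.}
Start from stage $j$. The resets affect a fraction $O(ne^{-T})$ of the rows, and the law of
the phases by $n^{-400}$. Both effects can be ignored. If $g$ vanishes on $A'$, it vanishes
somewhere in each new cell, and \eqref{coer} gives $\|\bar g\|_{L^2}\ls\ell'\cL(g)^{1/2}$.
Lemma \ref{good}(ii) and an integration by parts then yield
$|\cL(g,h)|\ls\delta\sqrt NL\,\cL(g)^{1/2}$. As in \eqref{almost},
$\|b\|_{\ell^2(\cC_s)}^2\ls\delta^2NL^2$. By \eqref{var}, $\cL(h)$ loses $O(N^{4\kappa}L^2)$
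in the mean. This is the first claim.

\smallskip\noindent\emph{2. Local bounds.}
For the second claim, start from stage $j-2$ at time $0$, and close each channel of
$\Lambda_2$ at rate one. In the absence of defects, this realizes stages $j-1,j,j+1$ at times
$T,2T,3T$. Proposition \ref{step} holds w.o.p.\ at each time $s\in[T,3T]$, with a length
$\ell(s)$. Since the total rate is polynomial, it holds w.o.p.\ at all jump times.

Fix $t\in[2T,3T]$. Let $\ell'=\ell(t)$, and let $A'$ and $K$ refer to time $t$. For
$z_0\in A'$ let $f=NK_{z_0,\cdot}$, with its negligible tail removed, and let $F$ be its
extension. Then $|F|\ls1$ and $\|f\|_2\ls\sqrt N$. Up to negligible errors, only channels
within $O(\ell')$ of $z_0$ matter, and we restrict all norms to such a disc. For
$T\le s\le t$ it contains $O(N\ell'^2/\ell(s)^2)$ channels. By (G1), \eqref{drift} and
\eqref{almost},
\begin{gather*}
e_z\ls\ell(s)^2,\qquad\sum e_z\ls N\ell'^2,\qquad\|J\|\ls\ell',\qquad
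\|b\|_2\ls\delta\sqrt N\ell',\\
\sum e_z(F)\ls N,\qquad\|b^F\|_{\ell^2(\cC_s)}\ls\delta\sqrt N .
\end{gather*}
Let $\eta=N^{-1/2+5\kappa}$. We apply \eqref{freed} four times on $[T,t]$, and use
$\ell(T)\le n^{-500}\ell'$ for the initial values.

(a) For $J_{xy}$, \eqref{J'} gives $\sum c_z^2\ls\theta\ell'^2$ and
$\sum\bar c_z\ls\sqrt\theta\|b\|_2$. So
\begin{equation}\label{Jflat}
|J_{xy}|\ls N^{-1/2+3\kappa}\ell',
\end{equation}
including the diagonal.

(b) Let $\Psi_x=(JFS)_{xx}=\sum_yW_{yx}F_y$. It is unchanged if $F$ is replaced by
$F^\circ=F-F_z$. By \eqref{S'} and \eqref{J'}, closing $z$ changes it by
$$
uS_{xz}\big[(JF^\circ S)_{xz}+(JF^\circ S)_{zx}\big]+u^2S_{xz}^2\Psi_z
+\bar u\,(J_{xz}+uS_{xz}b_z)(\bar J^F_{zx}+ub_z^FS_{zx}).
$$
By unitarity and \eqref{Jflat}, $\sum c_z^2\ls\eta^2\ell'^2$. The mean is at most
$C(|J_{xz}|+|b_z|)|b_z^F||S_{zx}|+C|S_{xz}||b_z||J^F_{zx}|$, whose sum over $z$ is
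$O(\eta\ell')$. Hence
\begin{equation}\label{Psi}
|\Psi_x|\ls\eta\ell'.
\end{equation}

(c) At time $T$, (R3) gives
$\cL(F,h)=-\sigma_{j-1}\int\varphi\Delta h+O(\ell')=O(\ell')$. In \eqref{L'}, the terms
$b_z^Fb_z$ add up to $O(\delta^2N\ell')$. Moreover $|\Psi_z|^2\le e_ze_z(F)$. Combining this
with \eqref{Psi},
$$
\sum_z|\Psi_z|^2\ls\min\big(N\ell(s)^2,\ N\eta^2\ell'^4/\ell(s)^2\big)\le N\eta\ell'^2 .
$$
At time $t$ we therefore have
\begin{equation}\label{Kb}
|Kb(z_0)|=N^{-1}|\cL(f,h)|\ls N^{-3/4+3\kappa}\ell'.
\end{equation}

(d) Let $\Theta=\Tr(FJFJ)$. With $X$ as in the proof of Lemma \ref{alg}, closing $z$ replaces
$F$ by $XFX^*=F+D$ in this trace. Here
$$
D=\bar u\,\delta_z\chi^*+u\,\chi\delta_z^*+c\,\delta_z\delta_z^*,\qquad
\chi=\1_{\{z\}^c}FS\delta_z,\qquad c=|u|^2(a_zF_z+b_z^F)-F_z .
$$
Each term of the increment $2\Tr(DJFJ)+\Tr(DJDJ)$ contains the factor $J\delta_z$ or its
adjoint. So $c_z\ls\ell'\sqrt{e_z}$. Since $\E u=\E u^2=0$ and $\E c=b_z^F/a_z$,
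$$
\bar c_z\ls|b^F_z|e_z+|b_z|\big(|(S^*FJFS)_{zz}|+\sqrt{e_z}\big).
$$
By the Schwarz inequality, $\sum\bar c_z\ls\delta N\ell'^2$. At time $T$, $J$ has range
$O(\ell(T))$, and (R3) gives
$\Theta=2\sigma_{j-1}\int\varphi^2|\nabla h|^2+O(\ell'^2)$. By Bernstein's inequality,
$\varphi=N\bar\rho^{-1}k*k(\cdot-z_0)+O(N^{-1/2})$. Thus, at time $t$,
$$
\sum_{x,y}K_{z_0x}K_{z_0y}|J_{xy}|^2=N^{-2}\Theta
=2\ell'^2\bar\rho^{-1}\|k*k\|_{L^2}^2|\nabla h(z_0)|^2+O(\delta\ell'^2/N).
$$
Up to $O(n^{-2})$,
$$
\ell'^2\|k*k\|_{L^2}^2=\int_{\mathbb R^2}\frac{1}{(1+p^2)^4}\frac{dp}{(2\pi)^2}=\frac1{12\pi}.
$$
Summing over $z_0$, we obtain
\begin{equation}\label{triangle}
\sum_{x,y}(K^2)_{xy}|J_{xy}|^2=\frac1{6\pi}\int|\nabla h|^2+O(\delta L^2).
\end{equation}

\smallskip\noindent\emph{3. The drift of $\cL^\sharp$.}
We compute the generator at time $t$, denoted by a dot. We write $\approx$ for equality up to
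$O(N^{-1/5}L^2)$. Off-diagonal entries of $S$, and all entries of $J/\ell'$, are $O(\eta)$.
Also $a_z=1+O(N^{-3/4})$. A sum over $q$ channels within range of each other has
$O(N^qL^2/\ell'^2)$ terms. By \eqref{var}, $\dot\cL(h)\approx-\|b\|^2$. By \eqref{J'},
\begin{equation}\label{b'}
b_x'=b_x+2\Re(uW_{xz})+|u|^2P_{xz}b_z .
\end{equation}
Writing $\|W\|^2=\sum_{x\ne y}|W_{xy}|^2$, we get
$$
(\|b\|^2)^{\cdot}\approx-\|b\|^2+2\|W\|^2+2\la b,Pb\ra .
$$
Multiplying \eqref{S'} and \eqref{J'},
\begin{equation}\label{W'}
\begin{split}
W'_{xy}=W_{xy}&+u(S_{xz}S_{zy}J_{yx}+S_{xy}S_{yz}J_{zx})+\bar u\,S_{xy}J_{yz}\bar S_{xz}\\
&+u^2S_{yz}^2W_{xz}+|u|^2\big(P_{xz}W_{zy}+S'_{xy}S_{yz}b_z\bar S_{xz}\big).
\end{split}
\end{equation}
In $\E|W'_{xy}|^2$, products of seven or more entries contribute $O(N^3\eta^7L^2)\approx0$.
Terms with coinciding indices can be added with an error $\approx0$. Hence
\begin{align*}
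(\|W\|^2)^{\cdot}\approx&-2\|W\|^2+3\sum_{x,y}(P^2)_{xy}|J_{xy}|^2
+4\sum_x\la W_{\cdot x},PW_{\cdot x}\ra\\
&+2\Re\sum_{x\ne y}P_{xy}J_{xy}(SbS^*)_{yx}.
\end{align*}
The last sum is at most $O(\theta)\|J\|_\HS\|b\|_2\approx0$. In the other terms, (G3) allows
us to replace $P$ by $K$. For the triple sum, this uses that $P$, $K$ and
$(|J_{xy}|^2/\ell'^2)$ have Hilbert--Schmidt norms $O(N\eta^2L/\ell')$. Then
$\la b,Kb\ra\approx0$ by \eqref{Kb}. Also $(KW_{\cdot x})(z_0)=\Psi_x/N$ and
$\|W_{\cdot x}\|_1\ls\ell'$. So $\sum_x\la W_{\cdot x},KW_{\cdot x}\ra\approx0$ by
\eqref{Psi}.

The terms $\|b\|^2$ and $\|W\|^2$ cancel in $\dot\cL^\sharp$. By \eqref{triangle}, what
remains is
$$
\dot\cL^\sharp\approx-3\sum_{x,y}(K^2)_{xy}|J_{xy}|^2\approx-\frac1{2\pi}\int|\nabla h|^2 .
$$
Take expectations, and integrate over $t\in[2T,3T]$.
\end{proof}

\section{The strong coupling regime}\label{sec:strong}

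All lengths in this section are at most $e^{Cn}$. An error is \emph{tiny} if its mean square
is at most $\exp(-n^{3/2})$. Let $\cA$ be a square or a square annulus of diameter comparable
to $L$. Its \emph{interior} consists of the sites at distance greater than $n^2$ from
$\cA^c$. We only move channels of the interior.

Let $h=(h^1,h^2)$ be the coordinates relative to the centre of $\cA$, cut off at distance
$CL$. Write $e_x=e_x(h^1)+e_x(h^2)$, $b=(b^{h^1},b^{h^2})$, and
$$
\cD(f)=\tfrac12\sum_{x\in\cA\text{ open}}e_x(f),\qquad\cD=\cD(h^1)+\cD(h^2).
$$
By \eqref{mass} and the decay of $s$, the rows outside $\cA$ change by tiny amounts. So
$\cD(f)$ differs from $\cL(f)$ by a constant and a tiny error, and \eqref{var} and
\eqref{fair} apply to it. In particular, it is a supermartingale up to tiny errors, which we
suppress. Let $\cD_\cA$ be the value of $\cD$ when the whole interior is closed. For a square
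of odd side $L$, define
$$
g(L)=L^{-2}\,\E\cD_\cA .
$$

Suppose that $\cA$ is tiled by squares of side $\varrho$, and close only their interiors. By
\eqref{mass}, a row is affected only by the tile to which it belongs. So $\cD$ is then a sum
of independent copies of the energy of a tile. Closing the rest, we find
\begin{equation}\label{subadd}
\E\cD_\cA\le g(\varrho)|\cA| .
\end{equation}

\subsection*{Thinning at range $r$}
Given $r>0$, let $t$ run from $-n^2$ to $0$. Close each interior channel $z$ at rate one, but
only while $e_z\le r^2e^{t/2}a_z$. Let $\cD_0$ be the initial energy, and let
$\mathsf a=\sum a_z$, summed over the interior. Each $a_z$ is a supermartingale under the
closing of other channels. The channels which are exempt at time $t$ contribute at most
$2\cD r^{-2}e^{-t/2}$ to $\mathsf a$. So
$\frac d{dt}\E\mathsf a\le-\E\mathsf a+2r^{-2}e^{-t/2}\E\cD_0$, and at the end
\begin{equation}\label{weight}
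\E\mathsf a\le1+4\E\cD_0/r^2 .
\end{equation}
By \eqref{var}, the thinning adds at most $Cr^2\E\cD_0$ to $\E\cD^2$. Closing the remaining
channels adds at most $CL^4\E\mathsf a$, because $e_z\le CL^2a_z$. Taking $r=L$, we obtain
\begin{equation}\label{second}
\E\cD_\cA^2\le C(\E\cD_0^2+L^4).
\end{equation}
In particular, starting from $\zeta=0$, $\E\cD_\cA^2\le Cn^2L^4$.

From now on, $M=n^{2\gamma}$.

\begin{lemma}\label{start}
There is $L_0\ge n^{100}$ with $\log L_0\le\pi\sigma+n^{1-c}$ and $g(L_0)\le M$.
\end{lemma}

\begin{proof}
Let $R=R_{j_*}$, and let $\cA$ be a square of blocks of side $L_0\asymp n^{100}R$. The bound
on $L_0$ follows from Proposition \ref{RG}. Impose $\zeta^{j_*}$ on the interior of $\cA$.
With probability at least $1-n^{-3000}$, there is no bad box, and the Wegner bounds needed
below hold. By \eqref{second}, the complementary event contributes $o(L_0^2)$ to
$\E\cD_\cA$.

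On the good event, the channels at distance greater than $n^{10}R$ from $\cA^c$ contribute at
most $n^{C\e}\sigma_{j_*}L_0^2$ to $\cD$, by (G1) and (G4). Let $\cA'$ be the boundary layer
of $\cA$ of width $2n^{10}R$. By \eqref{chain}, symmetry and the resolvent identity, the other
rows change by at most $e^{-n^2}$ if $\zeta^{j_*}$ is imposed on the interior of $\cA'$ only.
That configuration arises from $0$ by fair moves. So its mean energy in $\cA'$ is at most
$Cn|\cA'|=o(L_0^2)$. Finally, closing the remaining channels does not increase the conditional
mean of $\cD$.
\end{proof}

The next lemma shows that interference on three channels always costs energy.

\begin{lemma}\label{triple}
Let $J=J^{h^i}$ for $i=1$ or $2$, and let $\eta>0$ be small. Suppose that
$|J_{xy}S_{xw}S_{yw}|\ge\eta L$ for open interior channels $x,y,w$ with $w\ne x$. Then closing
these channels lowers the mean of $\cD$ by at least $\eta^{100}L^2$.
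\end{lemma}

\begin{proof}
We measure $J$, its diagonal $b$, and $W$ in units of $L$, so that $\|J\|\le C$. The mean loss
does not depend on the order of closing. By \eqref{var}, closing $z$ loses at least $b_z^2$.

We first show that closing a pair $x\ne z$ with $|W_{xz}|\ge\eta$ loses at least $\eta^{12}$.
We may assume $|b_x|,|b_z|\le\eta^6$. Close $z$ first. Since $a_z\ge P_{xz}\ge c\eta^2$, we
have $|u|\le C\eta^{-2}$. By \eqref{b'}, $b_x'$ is within $C\eta^2$ of $2\Re(uW_{xz})$. So
$\E b_x'^2\ge\eta^2$, and this is lost on closing $x$.

For the lemma, we may thus assume that all $|b|$ and all $|W|$ on $\{x,y,w\}$ are at most
$\eta^8$. The three channels are then distinct. Close $y$; again $|u|\le C\eta^{-2}$. By
\eqref{W'}, $W'_{wx}$ is within $C\eta^2$ of $u\alpha+\bar u\beta$, where
$\beta=S_{wx}J_{xy}\bar S_{wy}$ and $\alpha$ does not depend on $u$. Since $\E u^2=0$, we get
$\E|W'_{wx}|^2\ge\eta^2/2$. As $|W'_{wx}|\le C$, it exceeds $\eta/2$ with probability at least
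$c\eta^2$. Now apply the bound for pairs.
\end{proof}

\begin{lemma}\label{loss}
Let $\varrho\ge n^{100}$ and $g(\varrho)\le M$. Let $L\asymp n^{10}M^{35}\varrho$ be an odd
multiple of $\varrho$. Then
$$
g(L)\le\max\big(g(\varrho)-M^{-70000},\ 1/M\big).
$$
\end{lemma}

\begin{proof}
Let $\cA$ be a square of side $L$. Close the interiors of its tiles of side $\varrho$. Then
$\E\cD_0=g(\varrho)L^2$. There are more than $n^{20}$ independent tiles, each with second
moment at most $Cn^2\varrho^4$. So $\E\cD_0^2\le CM^2L^4$, and by \eqref{second},
\begin{equation}\label{UI}
\E\cD_\cA^2\le CM^2L^4 .
\end{equation}
We shall reach a configuration with few open channels, whose energy is carried by short
links.

Let $l=M^{-5}L$ and $r=M^{-35}L$. Put $f^i=l\exp(\sqrt{-1}\,h^i/l)$, and
$\cT=\cD-\cD(f^1)-\cD(f^2)$, where the energies of real and imaginary parts are added. Every
pair contributes a nonnegative amount to $\cT$. A pair at distance greater than $4l$
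contributes at least half of its share of $\cD$. Initially the links have length at most
$C\varrho$, so $\E\cT\le CML^2\varrho^2/l^2$.

\smallskip\noindent\emph{1. Reducing the weight.}
Thin at range $r$. By \eqref{weight}, $\E\mathsf a\le M^{72}$ afterwards. Taylor's formula
gives $|\cL f^i(z)|\le|b^{h^i}_z|+e_z/l$. If $z$ is closed at time $t$, then
$|b_z|\le re^{t/4}a_z$. By \eqref{var}, the mean increment of $\cT$ is then at most
$$
C\Big(\frac{|b_z|e_z}{la_z}+\frac{e_z^2}{l^2a_z}\Big)\le C\,\frac rl\,e^{t/4}e_z .
$$
Summing over $z$ and integrating over $t$, we obtain $\E\cT\le CM^{-29}L^2$.

\smallskip\noindent\emph{2. Reducing the number of channels.}
Let $a_*=M^{-100}$, and go once through the open interior channels. If $a_z<a_*$, let $\tau$
be a Brownian motion from $0$, stopped when $|\tau|=1$ or when $a_z'=a_*$ in \eqref{move}.
Move $z$ by $\tau$. This is a fair move. By conformal invariance, $z$ stays open with
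probability $\log(1-a_z)/\log(1-a_*)$. This lies between $(1-a_*)a_z/a_*$ and $a_z/a_*$.

The mean number of interior channels which remain open is thus at most
$\E\mathsf a/a_*\le M^{172}$. By \eqref{fair}, each move increases the mean of $\cT$ by at
most $Ca_*l^2a_z$. So we still have $\E\cT\le CM^{-29}L^2$.

\smallskip\noindent\emph{3. The dichotomy.}
Suppose that, with probability at least $M^{-6}$, there is now a triple as in Lemma
\ref{triple} with $\eta=M^{-600}$. Closing it, and then the rest, gives
$g(L)\le g(\varrho)-M^{-70000}$.

Otherwise, outside an event of probability $CM^{-6}$, there is no such triple, at most
$M^{178}$ interior channels are open, and $\cT\le M^{-23}L^2$. By \eqref{UI}, the exceptional
event contributes at most $CM^{-2}L^2$ to $\E\cD_\cA$. We bound $\cD$ on its complement.
Links longer than $4l$ contribute at most $2\cT$.

Consider next the shorter links which start within $10l$ of $\cA^c$. Let $\chi$ be a cutoff
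at scale $l$ which equals one within $20l$ of $\cA^c$. These links contribute at most
$C\sum_i\cD(\chi f^i)$. The functions $\chi f^i$ are $C$-Lipschitz, so the mean of this
supermartingale is at most $CMlL=CM^{-4}L^2$.

It remains to treat the short links which start from the other channels $x$. Let $Q$ be the
part of $[S,h^i]=J^{h^i}S$ formed by these links. Split the columns of $S$ in $\cA$ as
$S_1+S_2$, according to whether the distance is at most $4l$ or not. Then
$$
\|Q\|_\HS^2=\Tr(Q^*J^{h^i}S_1)+\Tr(Q^*J^{h^i}S_2).
$$
The first trace is a sum over at most $M^{534}$ interior triples, and each term is at most
$4l\eta L$. The second is at most $C\cD\|S_2\|_\HS\le C\cD\sqrt\cT/l\le CM^{-6}\cD$. Since
$\E\cD\le ML^2$, these bounds add up to $\E\cD_\cA\le CM^{-2}L^2$.
\end{proof}

Starting from Lemma \ref{start}, we apply Lemma \ref{loss} at most $M^{70001}\le n^{1/4}$
times. This yields a length $L_1$ with
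\begin{equation}\label{L1}
\log L_1\le\pi\sigma+n^{1-c},\qquad g(L_1)\le n^{-2\gamma}.
\end{equation}

\section{Completion of the proof}

\begin{proof}[Proof of Lemma \ref{upper}]
Let $B_r$ be the square of side $r$ centred at $0$. Let $x$ be a channel at $0$. With $B_r$
closed, let $\psi^r$ be the row of $\cG$ at $x$, restricted to $B_r^c$. Put
$\mathsf m(r)=\E\|\psi^r\|^{1/2}$. By \eqref{mass}, $\mathsf m\le1$.

Let $r\le e^{Cn}$ be an odd multiple of $L_1$. Close $B_r$ and $\cA=B_{5r}\setminus B_{3r}$,
and leave $O=B_{3r}\setminus B_r$ open. Up to tiny errors, the row at $x$ is still $\psi^r$
and is supported in $O$. Up to tiny errors, the norm $\|Q\|_\HS$ of
$Q=\1_OS\1_{B_{5r}^c}$ depends only on the disorder in $\cA$. Apply \eqref{subadd} and
\eqref{L1} to $\cA$, enlarged by one layer of tiles on each side, and close only $\cA$ and
the interiors of the tiles; we add the latter to the closed set and remove them from $O$ and
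from $B_{5r}^c$. This gives $\E\|Q\|_\HS^2\le Cn^{-2\gamma}$, because the links in $Q$ have
length at least $r$. For $r\ge9L_1$, all the preceding statements remain true with this
convention. We use it also in the definition of $\psi^r$, so that $B_r$ now includes the
interiors of the adjacent layer of tiles.

On closing $O$, the row becomes $\psi^r\omega(1-S_{OO}\omega)^{-1}Q$. The square root of its
norm is a constant times the mean of $|\psi^r\omega(1-S_{OO}\omega)^{-1}Q\mathsf g|^{1/2}$
over a standard complex Gaussian vector $\mathsf g$. Apply \eqref{kolm} to a common phase of
$\omega$. This gives a bound which does not involve the size of $O$, as in \cite{AENSS}:
$$
\mathsf m(5r)\le Cn^{-\gamma/2}\mathsf m(r)+\exp(-n^{5/4}).
$$
Given any constant $D$, after $C_Dn/\log n$ iterations we reach $r_0$ with
\begin{equation}\label{r0}
\mathsf m(r_0)\le(nr_0)^{-D},\qquad\log r_0\le\pi\sigma+C_Dn/\log n .
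\end{equation}
Closing the rest of the square of side $r_0+2L_1$ multiplies $\mathsf m$ by at most a power
of $nr_0$, by the same argument with the trivial bound on $\|Q\|_\HS$. So, as $D$ is arbitrary,
\eqref{r0} also holds for true squares, which $B_r$ denotes from now on.

Let $G^r$ be the resolvent with $V_v$ replaced by $-i\lambda$ outside $B_r$. Put
$\mathsf u(r)=\sup_{v\notin B_r}\E\|G^r(0,v)\|^{1/8}$. At $\eta=0$, with $\Omega=0$ outside
$B_r$,
$$
2i\lambda G^r=(1-\Omega)(1-s\Omega)^{-1}(s-1).
$$
Hence $\lambda\|G^r(0,v)\|\le\|\cG(0,v)\|$ for $v\notin B_r$, and
$\mathsf u(r_0)\le Cn\,\mathsf m(r_0)^{1/4}$. By continuity, $\mathsf u(r_0)$ is less than an
arbitrary fixed power of $1/nr_0$ for all small $\eta>0$.

Let $\hat G$ be the resolvent on $B_{r+2}$ with Dirichlet boundary conditions, and with
potential $-i\lambda$ on the layer $B_{r+2}\setminus B_r$. Its block on the layer has norm at
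most $1/\lambda$. The resolvent identity therefore gives
$\E\|\hat G(0,v)\|^{1/8}\le Cr\,\mathsf u(r)$ for $v$ in the layer.

Now let $|v|_\infty\ge r+10$, and expand $G(0,v)$ around $\hat G$ at both ends. The two outer
factors are independent. The middle factor consists of a block of $G$ between sites in or
next to the two layers, and of potentials on the layers. Given the potential in the two inner
squares, its moment of order $1/8$ is at most $n^C$, by \eqref{apriori} and H\"older's
inequality. Thus
$$
\E\|G(0,v)\|^{1/8}\le(nr)^C\mathsf u(r)^2 .
$$
The function $\|G(0,v)\|^{1/8}$ is subharmonic in a common factor $\vartheta$ of the
$\Omega_{v'}$ outside any square. So the same bound holds for $\mathsf u(2r+21)$. Iterating
from $r_0$, we obtain $\E\|G(0,v)\|^{1/8}\le\exp(-c|v|/r_0)$ for $|v|\ge Cr_0$. Together with
\eqref{apriori}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
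For a channel $x$ and $X\ge1$, let $\cF_x(X)$ be the event that there are $p,q\in\ell^2$ with
$$
q=S_0p,\qquad p_y=\omega_yq_y\ \ (y\ne x),\qquad|q_x|=1,\qquad\|q\|^2\le X .
$$
By unitarity, $|p_x|=1$ as well. The event does not depend on $\omega_x$, and its probability
does not depend on $x$.

Suppose that $\sum_x\cN_x(E)\le X$. For every $\phi$ supported at the origin, there is then a
solution of $(H-E)\psi=\phi$ with $\|\psi\|^2\le X\|\phi\|^2$. Put
$p=(U^T)^{-1}(H_0-E-i\lambda)\psi$ and $q=U(H_0-E+i\lambda)\psi$. Then $q=S_0p$ and
$p-\omega q=(U^T)^{-1}(1-\Omega)\phi$. Choose $\phi$ so that the latter is $\delta_x$. Then
$|q_x|=|p_x|\ge\frac12$. The eigenvalues of $\Omega_0$ have uniform density on the circle, so
$\|(1-\Omega_0)^{-1}\|\le n^{100}$ except with probability $Cn^{-99}$. Outside that event,
$\cF_x(n^{201}X)$ holds. With $t=j_*T$, it is thus enough to prove
\begin{equation}\label{goal}
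\PP(\cF_x(X))\le n^{-100}+X\exp(-t+n^{1-c})\qquad(X\le e^t).
\end{equation}

Run the scheme of Section \ref{sec:scheme} up to stage $j_*$, and then close all channels.
Write $A=A_{j_*}$. For a channel of $A$, the moduli of its moves add up to at most
$n^{1-\gamma/3}$. So $d_y\ge\exp(-n^{1-c})$ on $A$.

Given the past of a step, the pairs formed by the move of a channel and its final phase are
independent. Given its final phase too, a channel $y$ survives with probability at most
$e^{-T}\sup\Pi_y\le e^{-T+3|\tau_y|}$. Let $\PP_x$ be the conditional probability given $U$
and all $\omega_y$ with $y\ne x$. It follows that
\begin{equation}\label{palm}
\PP_x(x\in A)\le e^{-t},\qquad\PP_x(x,y\in A)\le\exp(-2t+n^{1-c})\quad(y\ne x).
\end{equation}

Let $\mathcal S_x$ be the event that $x\in A$ and that the box $\Lambda$ centred at its block
is good. On $\cF_x(X)$, choose $p,q$ independently of $\omega_x$ and of the moves. On
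$\mathcal S_x\cap\cF_x(X)$, the amplitudes \eqref{ab} satisfy $\beta=S^\Lambda\alpha$.
Moreover $|\beta_x|=|\alpha_x|\ge d_x/2$ and $|\alpha_y|\le2|q_y|/d_y$. By (G1) and (G2),
$$
|\alpha_x|\le\tfrac12|\alpha_x|
+\Big(\sum_{y\in A\cap\Lambda\setminus x}|\alpha_y|^2\Big)^{1/2}+e^{-n^2}\sqrt X .
$$
Therefore $\sum_{y\in A\setminus x}|q_y|^2\ge\exp(-n^{1-c})$. By Markov's inequality and the
second bound in \eqref{palm},
$$
\PP(\mathcal S_x\cap\cF_x(X))\le X\exp(-2t+n^{1-c}).
$$
On the other hand, by Proposition \ref{RG} and (R2), some channel $x$ has
$\PP(\mathcal S_x)\ge(1-n^{-100})e^{-t}$. For this $x$, the first bound in \eqref{palm} gives
$$
\PP(\mathcal S_x\cap\cF_x(X))\ge e^{-t}\big(\PP(\cF_x(X))-n^{-100}\big).
$$
This proves \eqref{goal}. Since $t\ge2\pi\sigma-n^{1-c}$, the lemma follows.
\end{proof}

\end{document}
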